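\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eqdf}{\stackrel{\mathrm{def}}{=}}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\mathbf D}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\ii}{\mathrm i}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\m}{\mathbf m}
\newcommand{\n}{\mathbf n}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\heta}{\hat\eta}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

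\title{The fractal Weyl law for Schottky surfaces\\ in the large cover limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Schottky surface whose limit set has dimension $\delta$, and let $X_n$ be a uniformly random degree $n$ cover of $X$. We prove that after $o(n)$ very thin handles are attached to $X_n$, the resonances, counted with weight $1/n$, converge to a deterministic measure $\mu_X$.

The support of $\mu_X$ lies in $\{\Re s\le\frac\delta2\}$ and contains the whole line $\Re s=\frac\delta2$. For every $r>0$ the mass of $\{\Re s\ge\frac\delta2-r,\ |\Im s|\le T\}$ lies, up to constants, between $T^{1+\delta}(\log T)^{-4}$ and $T^{1+\delta}$. So in the large cover limit the fractal Weyl law holds up to a logarithmic factor, in exactly the strips predicted by Jakobson and Naud.
\end{abstract}

\tableofcontents

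\section{Introduction}

Let $X=\Gamma\backslash\mathbb H$ be a connected orientable hyperbolic surface of infinite area, without cusps, with $\Gamma$ finitely generated and non-abelian. We call $X$ a \emph{Schottky surface}, and write $\delta=\delta(X)\in(0,1)$ for the Hausdorff dimension of the limit set $\Lambda$ of $\Gamma$.

This paper asks how many resonances such surfaces have just beyond their spectral gap. The \emph{resonances} of $X$ are the poles of the meromorphic continuation of $(\Delta_X-s(1-s))^{-1}$; see \cite{Bor} for background. They form a multiset $\mathcal R_X$, and we put
\[
\mathcal N_X(\sigma,T)\eqdf\#\{s\in\mathcal R_X:\ \Re s\ge\sigma,\ |\Im s|\le T\}.
\]

Two conjectures describe this function. The \emph{fractal Weyl law} \cite{LSZ,GLZ}, which goes back to Sj\"ostrand \cite{Sj1}, predicts that $\mathcal N_X(\sigma,T)$ has order $T^{1+\delta}$ in wide enough strips. Jakobson and Naud \cite{JN} conjectured that $\mathcal N_X(\sigma,T)$ is bounded for $\sigma>\frac\delta2$ and unbounded for $\sigma<\frac\delta2$.

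Much is known about upper bounds. The estimate $O(T^{1+\delta})$ is due to Zworski \cite{Zw} and Guillop\'e--Lin--Zworski \cite{GLZ}, and Pohl and Soares \cite{PS} made it uniform over covers. It has been improved to the right of $\frac\delta2$ \cite{Na2,Dy,Cu,So}, and essential spectral gaps are proved in \cite{Na1,BD,CD}. Lower bounds are far weaker. Guillop\'e and Zworski \cite{GZ} obtained $\Omega(T^{1-\epsilon})$ resonances in wide strips. Jakobson and Naud \cite{JN} found infinitely many with $\Re s>\frac\delta2-\delta^2-\epsilon$. We know of no published lower bound in a strip, for a Schottky surface, with exponent larger than one.

Magee and Naud \cite{MN1,MN2} proposed to study these questions for a uniformly random degree $n$ cover $X_n$ of $X$, as $n\to\infty$. They proved in \cite{MN2} that with probability tending to one $X_n$ has no new resonances in a given compact subset of $\{\Re s>\frac\delta2\}$; see also \cite{CMN}. We study the other side of the line $\Re s=\frac\delta2$, in the same limit.

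We allow a small perturbation of $X_n$. A \emph{handle of size $\epsilon$} is attached by removing two half discs of Euclidean radius $\epsilon$ from copies of a fundamental domain, far out in the funnels, and gluing their boundaries by an isometry (\S\S\ref{ss:handles}). The result is again a Schottky surface, and its Euler characteristic is smaller by one. Our main theorem is the following.

\begin{thm}\label{thm:main}
One can attach $o(n)$ handles to $X_n$, of size smaller than any power of $1/n$, so that the resulting surfaces $Y_n$ satisfy $\delta(Y_n)\to\delta$ and have the following property. There are $c,C,T_0>0$, depending only on $X$, such that for every $r\in(0,\frac\delta4]$ and every $T\ge\max(T_0,2/r)$, with probability tending to one as $n\to\infty$,
\[
c\,r\,\frac{T^{1+\delta}}{(\log T)^4}\ \le\ \frac1n\,\mathcal N_{Y_n}\Big(\frac\delta2-r,\,T\Big)\ \le\ C\,T^{1+\delta}.
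\]
\end{thm}

Theorem \ref{thm:main} follows from two results about a measure $\mu_X$ on $\C$ that depends only on $X$. It is the Riesz measure of the Fuglede--Kadison determinant of the transfer operator twisted by the regular representation (\S\S\ref{ss:measure}). We write $D(s,r)$ for a closed disc.

\begin{thm}\label{thm:density}
The measure $\mu_X$ has the following properties.
\begin{enumerate}
\item Its support lies in $\{\Re s\le\frac\delta2\}$ and contains the line $\{\Re s=\frac\delta2\}$.
\item For every $R>0$ and $t\in\R$ we have $\mu_X(D(\frac\delta2+\ii t,R))\le C_R(2+|t|)^\delta$.
\item For $T\ge T_0$ there is a subset of $[0,T]$ of measure at least $T/2$ such that for all $t$ in this subset and all $r\in[T^{-1},1]$,
\[
\mu_X\big(D(\tfrac\delta2+\ii t,r)\big)\ge c\,r^2\,\frac{T^\delta}{(\log T)^4}.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:limit}
One can attach $o(n)$ handles to $X_n$, of size smaller than any power of $1/n$, so that $\delta(Y_n)\to\delta$ and $\frac1n\sum_{s\in\mathcal R_{Y_n}}\delta_s\to\mu_X$ vaguely on $\{\Re s>0\}$, in probability.
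\end{thm}

These results fall short of the two conjectures. We let $n\to\infty$ before $T$, so we prove nothing about the resonances of one fixed surface as $T\to\infty$. We also do not remove the handles, whose positions depend on $X_n$. Their only purpose is to lift singular values of $1-\LL_{s,\rho_n}$ that are smaller than a power of $1/n$, where $\LL_{s,\rho_n}$ is the transfer operator of $X_n$. We expect that they are not needed.

We now turn to the analogy with graphs, where resonances correspond to eigenvalues of the non-backtracking operator. For random graphs these are predicted to fill a region whose edge is the analog of $\Re s=\frac\delta2$ \cite{SKZ}. McKenzie \cite{Mc} recently proved an Alon--Boppana bound at this edge, using a determinant on the limiting tree. Convergence of the whole spectrum of a sparse non-normal matrix needs a bound on its least singular value. He and Huang \cite{HH} obtained one for random regular digraphs, and we use the polynomial method of \cite{CGTH} near the hard edge as they do. Regularizing a non-normal spectrum by a tiny perturbation is an idea of \'Sniady \cite{Sn}, and was applied to resonances by Sj\"ostrand \cite{Sj2}. What has no analog for graphs is the frequency $T$. The transfer operator has about $T^\delta$ effective dimensions per sheet, and we must show that nearly that many contribute.

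We prove Theorem \ref{thm:density} by Girko's Hermitization \cite{Gi} and the Schur complement recursion on the Cayley tree. The nonlinear term of this recursion is governed by the operator with kernel $|x-y|^{-2s}$ on $\Lambda$, which appears in the fractal uncertainty principle \cite{DZ}. Its Schatten $4$-norm is nearly optimal for most frequencies (Lemma \ref{lem:S4}). This does not make the nonlinear term small in operator norm, so perturbation theory does not reach the exponent $\delta$. The main new point, in \S\ref{s:green}, is an operator valued function of the Green function that is almost invariant under the nonlinear step and convex under the linear step. It is related to the convex functions on the hyperbolic plane that Froese, Hasler and Spitzer \cite{FHS} used for the Anderson model on trees. The terms caused by time reversal symmetry are removed by Naud's Dolgopyat estimate \cite{Na1}.

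\section{Preliminaries}

\subsection{Boundary coding and Ruelle operators}

The facts in this subsection up to Proposition \ref{prop:ruelle} can be found in \cite[Ch.~14--15]{Bor} and \cite[\S2]{BD}. Let $\I=\{1,\dots,2d\}$ and $\bar i=i+d \bmod 2d$. There are open discs $D_i$, $i\in\I$, with real centers and disjoint closures, and free generators $\gamma_i=\gamma_{\bar i}^{-1}$ of $\Gamma$, such that $\gamma_i$ maps the exterior of $D_{\bar i}$ onto $D_i$. Put $\D=\bigcup D_i$, $I_i=\overline{D_i}\cap\R$ and $I=\bigcup I_i$. The Bowen--Series map $\mathcal T$ equals $\gamma_{\bar i}$ on $D_i$.

For a reduced word $\bi=(i_1,\dots,i_k)$ let $\gamma_\bi=\gamma_{i_1}\cdots\gamma_{i_k}$, $\bar\bi=(\bar i_k,\dots,\bar i_1)$ and $p_\bi=\gamma_\bi(\infty)$. Then
\begin{equation}\label{eq:deriv}
\gamma_\bi'(z)=\varrho_\bi\,(z-p_{\bar\bi})^{-2},\qquad \varrho_\bi=\varrho_{\bar\bi}>0 .
\end{equation}
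The image under $\gamma_\bi$ of the exterior of $D_{\bar i_k}$ is a disc that contains $p_\bi$, meets $\Lambda$, and has diameter comparable to $\varrho_\bi$. Moreover $e^{-Ck}\le\varrho_\bi\le Ce^{-ck}$ and $\sum_{|\bi|=k}\varrho_\bi^\delta\asymp1$.

The Ruelle operator on $C^1(I)$ is $\mathsf R_\zeta f(x)=\sum_{i\ne\bar j}\gamma_i'(x)^\zeta f(\gamma_ix)$ for $x\in I_j$. Let $\nu$ be the probability measure on $\Lambda$ with $\mathsf R_\delta^*\nu=\nu$. It gives every interval of length $\ell$ mass at most $C\ell^\delta$.

\begin{prop}\label{prop:ruelle}
\begin{enumerate}
\item There is a positive $\varphi=\mathsf R_\delta\varphi$ such that $\|\mathsf R_\delta^kf-\varphi\int f d\nu\|_\infty\le Ce^{-ck}\|f\|_{C^1}$.
\item For each $b>0$ there are $c,C>0$ such that $\|\mathsf R_\zeta^k\|_{C^1}\le C(1+|\Im\zeta|)^2e^{-ck}$ whenever $|\Re\zeta-\delta|\le c$ and $|\Im\zeta|\ge b$.
\end{enumerate}
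\end{prop}

Part 1 is the Ruelle--Perron--Frobenius theorem. For large $|\Im\zeta|$, part 2 is the main estimate of \cite{Na1}. For bounded $|\Im\zeta|$ it follows from \cite[Ch.~4]{PP} unless $(\mathcal T')^{\ii y}$ is cohomologous to a constant for some $y\neq0$. In that case so are all its powers, which the estimate for large $|\Im\zeta|$ excludes.

\subsection{Transfer operators and function spaces}

For $h\in(0,\infty]$ let $\D_h\cap D_j$ be the $h$-neighborhood of $\Lambda\cap D_j$ in the Poincar\'e metric of $D_j$. Let $H_h$ be the Bergman space of $\D_h$. By the Schwarz--Pick lemma there is $\theta<1$ with $\gamma_i(\D_h\setminus D_{\bar i})\subset\D_{\theta h}$. For $s=\sigma+\ii t$ define
\[
A_i(s)f(z)\eqdf\mathbf 1\{z\notin D_{\bar i}\}\,\gamma_i'(z)^sf(\gamma_iz),\qquad
\LL_{s,\rho}\eqdf\sum_{i\in\I}A_i(s)\otimes\rho(\gamma_i^{-1}),
\]
where $\rho$ is a unitary representation of $\Gamma$. Powers use the logarithm that is real on $\R$. A dot denotes the derivative in $s$. We will often use
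\begin{equation}\label{eq:NB}
A_iA_{\bar i}=\dot A_iA_{\bar i}=A_i\dot A_{\bar i}=0 .
\end{equation}

We write $\|\cdot\|_p$ for Schatten norms. If $h=1/T$, $\sigma$ is bounded and $|t|\le 2T$, then
\begin{equation}\label{eq:GLZ}
\|A_i\|\le C,\qquad \|A_i\|_1+\|\dot A_i\|_1\le CT^\delta
\end{equation}
on $H_h$, as in \cite{GLZ}. Indeed $\arg\gamma_i'=O(h)$ on $\D_h$, so $A_i$ and $\dot A_i$ are bounded from $H_{\theta h}$ to $H_h$. The restriction $H_h\to H_{\theta h}$ has trace norm $O(h^{-\delta})$, because $\D_{\theta h}$ is covered by $O(h^{-\delta})$ discs whose doubles lie in $\D_h$.

A degree $n$ cover $X_n$ is given by a permutation representation $\rho_n$ on $\C^n$. For the uniform random cover the $\rho_n(\gamma_i)$, $1\le i\le d$, are independent uniform permutations, and $X_n$ is connected with probability tending to one. The Selberg zeta function of $X_n$ is $Z_{X_n}(s)=\det(1-\LL_{s,\rho_n})$. For every Schottky surface, the zeros of the zeta function in $\Re s>0$ are the resonances, with multiplicity \cite[Ch.~10, 15]{Bor}, \cite{MN1}.

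\subsection{The limiting measure}\label{ss:measure}

Let $\lambda$ be the regular representation and put $N=N_s\eqdf1-\LL_{s,\lambda}$. Let $\tau$ be the tensor product of the trace on $H_h$ with the canonical trace of the group von Neumann algebra. Define
\[
u_\eta(s)\eqdf\frac12\,\tau\Big(\log\frac{N^*N+\eta^2}{1+\eta^2}\Big),\qquad u(s)\eqdf\lim_{\eta\to0}u_\eta(s).
\]
We have $u_{\eta'}\le u_\eta+O(\eta^2)$ locally uniformly for $\eta'\le\eta$, so the limit exists. It is the logarithm of the Fuglede--Kadison determinant of $N$. The functions $u_\eta$ are smooth and subharmonic, $u$ is subharmonic, and $1-AB$ and $1-BA$ have the same determinant when $A$ and $B$ are of trace class \cite{Br}.

The function $u$ does not depend on $h$. To see this, let $h<h'<h/\theta$, or let $h$ be large and $h'=\infty$. The transfer operators on $H_h$ and $H_{h'}$ are then the products, in the two orders, of the restriction $H_{h'}\to H_h$ and a trace class operator in the other direction. For the same reason their spectral radii agree. We define
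\[
\mu_X\eqdf\frac1{2\pi}\Delta u,\qquad \mu_\eta\eqdf\frac1{2\pi}\Delta u_\eta .
\]

Calder\'on, Magee and Naud \cite{CMN} proved that $\|\LL_{s,\lambda}^k\|\to0$ as $k\to\infty$ when $\sigma>\frac\delta2$. By \eqref{eq:NB} only reduced words occur in $\LL_{s,\lambda}^k$, so $\tau(\LL_{s,\lambda}^k)=0$ for $k\ge1$. Hence
\begin{equation}\label{eq:right}
u=0\ \text{ on }\{\sigma>\tfrac\delta2\},\ \text{ and }u_\eta\to0\text{ there, locally uniformly with all derivatives.}
\end{equation}
In particular $u_\eta\to u$ in $L^1_{\rm loc}(\C)$ and $\mu_\eta\to\mu_X$ vaguely. By \eqref{eq:GLZ}, $u\le C(2+|t|)^\delta$ for bounded $\sigma$. Jensen's formula at $\frac\delta2+1+\ii t$ now gives Theorem \ref{thm:density}(2).

\section{Deterministic a priori bounds}

In \S\S3--5 we fix $t_0>0$, take $T$ large, and assume $t_0\le|t|\le T$. We work on $H=H_{1/T}$ and put
\[
L\eqdf\log T,\qquad T^{-2}\le w\le c_0/L,\qquad \B\eqdf\{s:\ |\Re s-\tfrac\delta2|\le w,\ |\Im s-t|\le w\}.
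\]
The small constant $c_0$ is chosen last. Constants $c,C$ depend on $X$ and $t_0$ but not on $c_0$. From now on $s\in\B$ and $\sigma=\Re s$.

\subsection{A fourth moment}

Let $M_s$ be the operator on $L^2(\nu)$ whose kernel is $|x-y|^{-2s}$ when $x$ and $y$ lie in different intervals $I_j$, and zero otherwise.

\begin{lem}\label{lem:S4}
We have $\int_0^T\|M_{\delta/2+\ii t}\|_4^4\,dt\le CT^{1-\delta}\log T$. Also $\|M_s\|_4\le C\|M_{s'}\|_4$ if $|s-s'|\le1$.
\end{lem}

\begin{proof}
The fourth power of the norm is the integral against $\nu^{\otimes4}$ of $e^{-2\ii t\ell}$ times a bounded function independent of $t$. Here
\[
\ell=\log\frac{|x-y|\,|x'-y'|}{|x-y'|\,|x'-y|},
\]
and neither $x$ nor $x'$ lies in the same interval as $y$ or $y'$. Integrating against $e^{-t^2/T^2}dt$ bounds the integral in the lemma by $CT\int e^{-T^2\ell^2}d\nu^{\otimes4}$. On each admissible interval, $\ell$ is monotone in $x$ with $|\partial_x\ell|\ge c|y-y'|$. So the $x$ integral is at most $C\min(1,(T|y-y'|)^{-\delta})$. The integral of this over $y,y'$ is $O(T^{-\delta}\log T)$.

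For the second claim, $|x-y|^{2s'-2s}$ is smooth on a neighborhood of the support of the kernel. Expanding a smooth periodic extension in a Fourier series shows that it is a bounded multiplier of every Schatten class.
\end{proof}

We put
\begin{equation}\label{eq:kappa}
\kappa\eqdf\sup_{s\in\B}\|M_s\|_4^4+T^{-2},\qquad\text{so that}\qquad T^{-2}\le\kappa\le C .
\end{equation}

\subsection{Mixing}

For $p\in I_j$ let $e_p(z)=\mathbf 1\{z\notin D_j\}((z-p)^2)^{-s}$, an element of $H$. For real $p\in\D_{1/2T}$ let $\ev_p$ be evaluation at $p$. These objects and their derivatives in $p$ have norm at most $T^C$. Define
\[
E_0\eqdf\int e_ye_y^*\,d\nu(y),\qquad F_0\eqdf\int\ev_x^*\ev_x\,d\nu(x).
\]
Then $F_0^{1/2}E_0^{1/2}$ has the same nonzero singular values as $M_s$, and $\tr(F_0E_0)\asymp1$. For an operator $W$ on $H$ let
\[
\Phi(W)=\sum_iA_iWA_i^*,\qquad\Psi(W)=\sum_iA_i^*WA_i,\qquad\mathcal C(W)=\sum_iA_iWA_{\bar i}.
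\]
We have $A_ie_y=0$ for $y\in I_i$, and $A_ie_y=\gamma_{\bar i}'(y)^se_{\gamma_{\bar i}y}$ otherwise. Since $\mathsf R_\delta^*\nu=\nu$,
\begin{equation}\label{eq:eigen}
\Phi^j(E_0)=\int\big((\mathcal T^j)'\big)^{\delta-2\sigma}e_ye_y^*\,d\nu,\qquad
\Psi^j(F_0)=\int\big((\mathcal T^j)'\big)^{\delta-2\sigma}\ev_x^*\ev_x\,d\nu .
\end{equation}

\begin{lem}\label{lem:mix}
Suppose $wk\le1$. Then $\|\Phi^k(1)\|\le T^C$. If also $k\ge CL$, there is $c_k\asymp1$ such that for $W\ge0$,
\[
\pm\big(\Phi^k(W)-c_k\tr(F_0W)E_0\big)\le Cwk\tr(F_0W)E_0+T^Ce^{-ck}\|W\| .
\]
The same statements hold for $\Psi$ with $E_0$ and $F_0$ exchanged. For all $W$ and such $k$, $\|\mathcal C^k(W)\|\le T^Ce^{-ck}\|W\|$.
\end{lem}

\begin{proof}
Let $A_\bi=A_{i_k}\cdots A_{i_1}$, so that $A_\bi f=\varrho_\bi^s\,e_{p_{\bar\bi}}\cdot(f\circ\gamma_\bi)$ by \eqref{eq:deriv}. Thus $\|A_\bi\|\le T^C\varrho_\bi^\sigma$, which gives the first claim. For $k\ge CL$,
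\begin{equation}\label{eq:rankone}
A_\bi=\varrho_\bi^s\big(e_{p_{\bar\bi}}\ev_{p_\bi}+O(T^Ce^{-ck})\big).
\end{equation}

For $f,g\in C^1(I)$ put $S(\zeta;f,g)=\sum_{|\bi|=k}\varrho_\bi^\zeta f(p_\bi)g(p_{\bar\bi})$. Split $\bi=\bj\bk$ into two nearly equal halves. Then $\varrho_\bi=\gamma_\bj'(p_\bk)\varrho_\bk$, $p_\bi=\gamma_\bj p_\bk$ and $|p_{\bar\bi}-p_{\bar\bk}|\le Ce^{-ck}$. Hence for $|\Re\zeta-\delta|\le2w$,
\[
S(\zeta;f,g)=\sum_\bk\varrho_\bk^\zeta\,(\mathsf R_\zeta^{|\bj|}f)(p_\bk)\,g(p_{\bar\bk})+O\big(e^{-ck}\|f\|_{C^1}\|g\|_{C^1}\big).
\]
Apply Proposition \ref{prop:ruelle}, and use the symmetry $S(\zeta;f,g)=S(\zeta;g,f)$. Up to errors $T^Ce^{-ck}\|f\|_{C^1}\|g\|_{C^1}$ we obtain
\[
S(\delta;f,g)=c_k\int fd\nu\int g\,d\nu,\qquad S(2s;f,g)=0,\qquad\text{where }c_k\eqdf S(\delta;1,1).
\]
By duality this also holds for operator valued $g$. Functions defined only on $\R\cap\D_{1/2T}$ are first multiplied by a cutoff equal to one on $\D_{1/4T}$.

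By \eqref{eq:rankone}, up to an error $T^Ce^{-ck}\|W\|$, we have $\Phi^k(W)=S(2\sigma;f,g)$ with $f(p)=\ev_pW\ev_p^*$ and $g(p)=e_pe_p^*$. All terms of this sum are positive, and $\varrho_\bi^{2\sigma}=(1+O(wk))\varrho_\bi^\delta$. This proves the claim for $\Phi$, and $\Psi$ is similar. Finally $\mathcal C^k(W)=\sum_\bi A_\bi WA_{\bar\bi}$ equals $S(2s;f,g)$ up to the same error, with $f(p)=\ev_pWe_p$ and $g(p)=e_p\ev_p$.
\end{proof}

\subsection{Normalizing weights}

We replace $E_0$ and $F_0$ by invertible operators. Take $k_1\asymp L$ so large that the error $T^Ce^{-ck_1}$ in Lemma \ref{lem:mix} is at most one. For a large constant $\alpha$ put
\[
E\eqdf E_0+T^{-\alpha}\sum_{j<k_1}\Phi^j(1),\qquad F\eqdf F_0+T^{-\alpha}\sum_{j<k_1}\Psi^j(1).
\]
These depend continuously on $s$ and satisfy $T^{-\alpha}\le E,F\le T^C$. Also $\|E^{1/2}-E_0^{1/2}\|+\|F^{1/2}-F_0^{1/2}\|\le T^{C-\alpha/2}$, with $C$ independent of $\alpha$. We fix $\alpha$ so large that the errors caused below by replacing $E,F$ with $E_0,F_0$ are $O(T^{-20})$. From now on constants may depend on $\alpha$. We have
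\[
\Phi(E)-E=\Phi(E_0)-E_0+T^{-\alpha}(\Phi^{k_1}(1)-1).
\]
So \eqref{eq:eigen} and Lemma \ref{lem:mix} give
\begin{equation}\label{eq:super}
\Phi(E)\le(1+\vartheta)E,\qquad\Psi(F)\le(1+\vartheta)F,\qquad\vartheta\eqdf Cw+T^{-1}.
\end{equation}

On $H\oplus H$ let $J=\begin{pmatrix}0&1\\1&0\end{pmatrix}$, $\mathcal D=\diag(E,F)^{1/2}$ and
\begin{gather*}
b_i\eqdf\mathcal D^{-1}\diag(A_i,A_{\bar i}^*)\mathcal D,\qquad \m\eqdf\mathcal DJ\mathcal D,\\
\Omega=\diag(\Omega_1,\Omega_2)\eqdf\mathcal D\diag(F_0,E_0)\mathcal D,\qquad
\diag(\Pi_1,\P i_2)\eqdf\mathcal D^{-1}\diag(E_0,F_0)\mathcal D^{-1}.
\end{gather*}
Note that $b_ib_{\bar i}=0$ and $0\le\Pi_j\le1$.

A \emph{family} is a tuple $W=(W^i)_{i\in\I\cup\{0\}}$ of operators on $H\oplus H$, with norm $\max_i\|W^i\|$. Algebraic operations and inequalities are understood index by index, and subscripts $11,12,21,22$ denote blocks. Define the completely positive map
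\[
\Theta(W)^i\eqdf\sum_{l\in\I,\ l\ne\bar i}b_lW^lb_l^*,
\]
where no term is omitted for $i=0$. For $j=1,2$ put
\[
\omega_j(W)\eqdf\tr\big(\Omega_j\Theta(W)^0_{jj}\big),\qquad
\|W\|_\omega^2\eqdf\sum_{i\in\I}\tr\big(b_i^*\Omega b_i\,W^{i*}W^i\big)+\tr\big(\Omega\,W^{0*}W^0\big).
\]
The functional $\omega_j$ depends only on the block $W_{jj}$, and we also apply it to that block.

\begin{lem}\label{lem:linear}
There is $k\asymp L$ such that the following hold for every family $W$ and $j=1,2$.
\begin{enumerate}
\item $\Theta(1)\le1+\vartheta$ and $\|\m\|+\tr\Omega\le C$. If $W\ge0$ then $\omega_j(\Theta W)\le(1+\vartheta)\omega_j(W)$.
\item $\|\m W\|_\omega\le C\sqrt\kappa\,\|W\|$.
\item If $W_{jj}\ge0$, then $0\le\Theta^k(W)^i_{jj}\le\Theta^k(W)^0_{jj}$ and
\[
\Theta^k(W)^0_{jj}=c_{k-1}\omega_j(W)\Pi_j+O\big((wL+T^{-1})\|W_{jj}\|\big).
\]
\item $\|\Theta^k(W)_{12}\|\le T^{-20}\|W_{12}\|$, and likewise for the block $21$.
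\end{enumerate}
\end{lem}

\begin{proof}
Let $\Theta_0(B)=\sum_lb_lBb_l^*$ for a single operator $B$. After conjugation by $\mathcal D$ it acts on the four blocks by $\Phi$, $\mathcal C$, $B\mapsto\mathcal C(B^*)^*$ and $\Psi$. Since $b_lb_{\bar l}=0$,
\begin{equation}\label{eq:cavity}
b_l\Theta(W)^lb_l^*=b_l\Theta(W)^0b_l^*,\qquad\text{so}\qquad\Theta^k(W)^0=\Theta_0^{k-1}(\Theta(W)^0).
\end{equation}
By \eqref{eq:eigen}, $\sum_lb_l^*\Omega b_l$ lies between $(1\pm Cw)\Omega$. Part 1 follows from this and \eqref{eq:super}. Parts 3 and 4 follow from Lemma \ref{lem:mix} if $k/L$ is a large enough constant.

For part 2, up to $O(T^{-20})$ in operator norm, $\m$ is an operator with $\|\cdot\|_4\le C\kappa^{1/4}$. Also $\|\Omega^{1/2}\|_4\le C\kappa^{1/4}$ and $b_i^*\Omega b_i\le2\Omega$. Apply H\"older's inequality to $\m W^i\Omega^{1/2}$.
\end{proof}

We fix this $k$, and take $c_0$ so small that $k\vartheta\le1$.

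\section{The Green function on the tree}\label{s:green}

The main result of this section is the following. Let
\[
a_*^2\eqdf\frac{c_1w}{L\kappa},
\]
where $c_1\le1$ is a small constant. Then $a_*\le T$ and $La_*\sqrt\kappa\le\sqrt{c_0}$.

\begin{prop}\label{prop:continuum}
For all small enough $\eta>0$ there is a compact connected set $\mathcal K\subset\B$ of diameter at least $2w$ on which $\partial_\sigma u_\eta\le-ca_*^2$.
\end{prop}

Below, $o(1)$ refers to $\eta\to0$ with all other parameters fixed, uniformly in $s\in\B$.

\subsection{The recursion}

Consider the self-adjoint operator
\[
\mathbf H\eqdf\begin{pmatrix}0&N\\N^*&0\end{pmatrix}=J\otimes1+\sum_i\mathsf a_i\otimes\lambda(\gamma_i^{-1}),\qquad\mathsf a_i\eqdf-\diag(A_i,A_{\bar i}^*)J .
\]
It is a nearest neighbor operator on the Cayley tree of $\Gamma$, and $\mathsf a_i^*=\mathsf a_{\bar i}$. Let $G^0$ be the diagonal entry of $(\mathbf H-\ii\eta)^{-1}$ at the identity. Let $G^i$ be the corresponding entry at the root of a branch, when $\mathbf H$ is compressed to the branch joined to the identity by $\mathsf a_i$. The Schur complement formula gives
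\[
G^i=\Big(J-\ii\eta-\sum_{l\ne\bar i}\mathsf a_lG^l\mathsf a_l^*\Big)^{-1},\qquad i\in\I\cup\{0\}.
\]

For $\beta>0$ let $\mathcal D_\beta=\mathcal D\diag(\beta^{1/2},\beta^{-1/2})$ and $\heta=\diag(\heta_1,\heta_2)=\eta\mathcal D_\beta^{-2}$. Define families $\Sigma$ and $\Xi$ by
\begin{equation}\label{eq:defSigma}
G=(J-\mathcal D_\beta\Sigma\mathcal D_\beta)^{-1}=J+J\mathcal D_\beta\,\Xi\,\mathcal D_\beta J .
\end{equation}
By \eqref{eq:NB}, $\mathsf a_lJ\mathsf a_l^*=0$. So the recursion becomes
\begin{equation}\label{eq:rec}
\Sigma=\ii\heta+\Theta(\Xi),\qquad\Xi=(\Sigma^{-1}-\m)^{-1}=\Sigma+\Sigma\m\Xi .
\end{equation}
Conjugation by $\diag(1,-1)$ changes the sign of $\mathbf H$. Therefore
\begin{equation}\label{eq:chiral}
\Sigma=\begin{pmatrix}\ii V&R\\R^*&\ii U\end{pmatrix},\qquad V\ge\heta_1,\quad U\ge\heta_2,
\end{equation}
and $\Xi$ has the same form, with positive imaginary part.

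Let $\varepsilon=\diag(\varepsilon_1,\varepsilon_2)\eqdf T^{-5}\diag(\|V\|,\|U\|)$. For a family $W$ put
\[
Q_\Sigma(W)\eqdf W^*(\Im\Sigma+\varepsilon)^{-1}W,\qquad Q_\Xi(W)\eqdf W^*(\Im\Xi+\varepsilon)^{-1}W,\qquad P\eqdf Q_\Sigma(\Sigma).
\]
Thus
\begin{equation}\label{eq:P11}
P_{11}=V(V+\varepsilon_1)^{-1}V+R(U+\varepsilon_2)^{-1}R^* .
\end{equation}
The block $P_{11}$ is proportional to $\beta^{-1}$, and $P_{22}$ is proportional to $\beta$. We fix $\beta$ so that their norms agree, and set
\[
a=a(s,\eta)\eqdf\|P_{11}\|=\|P_{22}\|,\qquad v_1\eqdf\tr(\Omega_1V^0),\qquad v_2\eqdf\tr(\Omega_2U^0).
\]
The function $a$ is continuous in $s$. By \eqref{eq:cavity}, $\omega_1(V)\asymp v_1$ and $\omega_2(U)\asymp v_2$.

\subsection{An almost invariant convex function}

The point of the next lemma is that $\m\Sigma$ is not assumed to be small.

\begin{lem}\label{lem:horo}
Suppose $a\le T$ and let $K=1+\Xi\m$. Then $\|\Sigma\|+\|\Xi\|\le Ca$, and for every family $W$,
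\begin{gather}
Q_\Xi(KW)\le(1+3/T)\,Q_\Sigma(W),\label{eq:nonlin}\\
Q_\Sigma(\Theta W)\le(1+\vartheta)\Theta(Q_\Xi(W)),\qquad Q_\Sigma(\ii\heta+\Theta W)\le\heta+(1+\vartheta)\Theta(Q_\Xi(W)).\label{eq:convex}
\end{gather}
In particular $Q_\Xi(\Xi)\le2P$ and $P\le\heta+(1+C\vartheta)\Theta(P)$.
\end{lem}

\begin{proof}
We have $\|P\|\le2a$, that is,
\begin{equation}\label{eq:SS}
\Sigma\Sigma^*\le2a(\Im\Sigma+\varepsilon).
\end{equation}
Since $\|\varepsilon\|\le T^{-5}\|\Sigma\|$, this gives $\|\Sigma\|\le4a$.

By \eqref{eq:rec} we have $\Xi=K\Sigma$, $K^{-1}=1-\Sigma\m$ and $\Im(\Xi^{-1})=\Im(\Sigma^{-1})$. Hence $\Im\Xi=K(\Im\Sigma)K^*$ and
\[
Q_\Xi(KW)=W^*\big(\Im\Sigma+(1-\Sigma\m)\varepsilon(1-\Sigma\m)^*\big)^{-1}W .
\]
By Cauchy--Schwarz and \eqref{eq:SS},
\[
(1-\Sigma\m)\varepsilon(1-\Sigma\m)^*\ge(1-T^{-1})\varepsilon-T\,\Sigma\m\varepsilon\m\Sigma^*\ge(1-T^{-1})\varepsilon-CT^{-4}a^2(\Im\Sigma+\varepsilon).
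\]
As $a\le T$, this proves \eqref{eq:nonlin}. Taking $W=\Sigma$ gives $Q_\Xi(\Xi)\le2P$, and then $\|\Xi\|\le Ca$ as before.

For \eqref{eq:convex}, apply $\Theta$ to each entry of the positive matrix
\[
\begin{pmatrix}(1+\vartheta)^{-1}(\Im\Xi+\varepsilon)&W\\W^*&(1+\vartheta)Q_\Xi(W)\end{pmatrix}.
\]
For the second inequality also add $\begin{pmatrix}\heta&\ii\heta\\-\ii\heta&\heta\end{pmatrix}\ge0$. Since $\Theta(\varepsilon)\le(1+\vartheta)\varepsilon$, the upper left entry is at most $\Im\Sigma+\varepsilon$ in both cases. Taking Schur complements gives \eqref{eq:convex}. The last claim is the case $W=\Xi$.
\end{proof}

We also need to compare the two diagonal blocks of $G^0$.

\begin{lem}\label{lem:ward}
For $\eta\le1$ we have $c\eta\le\|G^0_{11}\|\le T^C\|G^0_{22}\|$, and the same with the blocks exchanged.
\end{lem}

\begin{proof}
Let $f(x)=\eta/(x+\eta^2)$. Then $-\ii G^0_{11}$ and $-\ii G^0_{22}$ are the diagonal entries at the identity of $f(NN^*)$ and $f(N^*N)$. The lower bounds follow from $\|N\|\le C$.

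Since $N-1$ is of trace class, $\tau((N^*N)^j-(NN^*)^j)=0$ for all $j$. Hence
\[
\tau\big(f(NN^*)-f(1)\big)=\tau\big(f(N^*N)-f(1)\big)=\frac{\tau\big(f(N^*N)(1-N^*N)\big)}{1+\eta^2}.
\]
All entries of the positive operator $f(N^*N)$ have norm at most $\|G^0_{22}\|$. So the right side is at most $T^C\|G_{22}^0\|$ by \eqref{eq:GLZ}.

By convexity $f(NN^*)-f(1)-f'(1)(NN^*-1)\ge0$, and $|f'(1)|\le\eta$. The diagonal entry of this operator has norm at most its trace. This gives $\|G^0_{11}\|\le T^C(\|G^0_{22}\|+\eta)$.
\end{proof}

\subsection{Comparison with the linear recursion}

\begin{lem}\label{lem:main}
Suppose $a\le a_*$. Then $T^{-C}\eta\le\heta\le T^C\eta$, and
\begin{gather}
a\le Cv_j+T^C\eta\qquad(j=1,2),\label{eq:av}\\
\|\Sigma-\Theta^k\Sigma\|_\omega+\|\Xi-\Theta^k\Sigma\|_\omega\le CLa^2\sqrt\kappa+o(1).\label{eq:close}
\end{gather}
\end{lem}

\begin{proof}
Steps 1 and 2 are written for the first block. They hold equally for the second.

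\emph{Step 1.} Consider the seminorms
\[
\sn W\eqdf\omega_1(Q_\Sigma(W))^{1/2},\qquad\sn W_0\eqdf\tr\big(\Omega_1Q_\Sigma(W)^0_{11}\big)^{1/2}.
\]
By \eqref{eq:convex} and Lemma \ref{lem:linear}(1), both $\sn{\Theta W}$ and $\sn{\Theta W}_0$ are at most $(1+\vartheta)\omega_1(Q_\Xi(W))^{1/2}$. Since $\heta\le\Im\Sigma$, both seminorms of $\ii\heta$ are at most $C\|\heta_1\|^{1/2}$.

Let $\Delta_j=\Sigma-\Theta^j\Sigma$. Using $\Xi=K\Sigma$ we get the identity
\[
\Delta_{j+1}=\ii\heta+\Theta\big(K\Delta_j+\Xi\m\,\Theta^j\Sigma\big).
\]
The term $K\Delta_j$ is controlled by \eqref{eq:nonlin}. For $j\le k$ we have $\|\Theta^j\Sigma\|\le Ca$, so Lemma \ref{lem:linear}(2) gives
\[
\omega_1\big(Q_\Xi(\Xi\m\,\Theta^j\Sigma)\big)\le\|Q_\Xi(\Xi)\|\,\|\m\,\Theta^j\Sigma\|_\omega^2\le Ca^3\kappa .
\]
Thus both seminorms of $\Delta_{j+1}$ are at most $(1+C\vartheta)\sn{\Delta_j}+Ca^{3/2}\sqrt\kappa+C\|\heta_1\|^{1/2}$. As $\Delta_0=0$,
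\begin{equation}\label{eq:duhamel}
\sn{\Delta_k}+\sn{\Delta_k}_0\le CL\big(a^{3/2}\sqrt\kappa+\|\heta_1\|^{1/2}\big).
\end{equation}

\emph{Step 2.} Iterate the last inequality of Lemma \ref{lem:horo} $k$ times and apply Lemma \ref{lem:linear}(3). This gives
\[
a\le C\omega_1(P)+C(wL+T^{-1})a+CL\|\heta_1\|.
\]
We estimate $\omega_1(P)$ using \eqref{eq:P11}. The first term there contributes at most $Cv_1$. For the second, write $R^*=(\Delta_k)_{21}+(\Theta^k\Sigma)_{21}$. Since $\Im\Sigma+\varepsilon$ is block diagonal, $(\Delta_k)_{21}$ contributes at most $2\sn{\Delta_k}^2$. By \eqref{eq:P11}, $\|R\|^2\le2a\|U\|$. So by Lemma \ref{lem:linear}(4), $(\Theta^k\Sigma)_{21}$ contributes at most $CT^{-40}a\|U\|/\varepsilon_2\le a/T$. Altogether
\[
a\le Cv_1+C\big(L^2a^2\kappa+wL+T^{-1}\big)a+CL^2\|\heta_1\|.
\]
The bracket is at most $3c_0$. For small $c_0$ we conclude that
\begin{equation}\label{eq:av2}
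a\le Cv_j+CL^2\|\heta_j\|,\qquad j=1,2.
\end{equation}

\emph{Step 3.} We bound $\beta$. By \eqref{eq:defSigma}, $\|G^0_{22}\|\le T^C\beta a$. By Lemma \ref{lem:ward}, $\eta$ and $\|G^0_{11}\|$ are then at most $T^C\beta a$. Hence $\|\heta_2\|$ and $\|\Xi^0_{22}\|$ are at most $T^C\beta^2a$. By \eqref{eq:rec} and Lemma \ref{lem:linear}(2),
\[
v_2\le C\|\Xi^0_{22}\|+Ca^2\sqrt\kappa .
\]
Inserting this in \eqref{eq:av2} and absorbing the last term gives $a\le T^C\beta^2a$. So $\beta\ge T^{-C}$, and by symmetry $\beta\le T^C$.

The bounds on $\heta$ and \eqref{eq:av} follow. Finally $\Im\Sigma+\varepsilon\le Ca$, so \eqref{eq:duhamel} for the two blocks bounds $\|\Delta_k\|_\omega$ as in \eqref{eq:close}. Also $\|\Xi-\Sigma\|_\omega=\|\Sigma\m\Xi\|_\omega\le Ca^2\sqrt\kappa$.
\end{proof}

\subsection{Crossing the critical line}

\begin{lem}\label{lem:sides}
For small $\eta$ we have $a<a_*$ on the right side of $\B$, and $a>a_*$ on the left side.
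\end{lem}

\begin{proof}
On the right side $\LL_{s,\lambda}$ has spectral radius less than one. Only reduced paths contribute to its powers, and a reduced path between two points of a branch stays in the branch. So the Neumann series for $N^{-1}$ converges on every branch, and its diagonal entry is $1$. It follows that $G=J+O(\eta)$. With $\beta=1$ we then have $\Sigma=O(\eta)$ and $\Im\Sigma\ge T^{-C}\eta$. Hence $a=o(1)$.

Now let $\sigma=\frac\delta2-w$ and suppose that $a\le a_*$. By \eqref{eq:rec} and \eqref{eq:cavity},
\[
\Sigma^0=\ii\heta+\Theta_0(\Sigma^0)+\Theta(\Sigma\m\Xi)^0 .
\]
Fix $l$ with $(\mathcal T^l)'\ge2$ on $\Lambda$. Iterate this identity $l$ times and take the trace of the block $11$ against $\Omega_1$. By \eqref{eq:eigen} the term $\Theta_0^l(\Sigma^0)$ contributes at least $2^{2w}v_1$. The terms with $\heta$ contribute at least $T^{-C}\eta$. The remaining terms are traces of
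\[
(\Sigma^i\m\Xi^i)_{11}=\Sigma^i_{11}\m_{12}\Xi^i_{21}+\Sigma^i_{12}\m_{21}\Xi^i_{11}
\]
against positive operators bounded by $C(b_i^*\Omega b_i)_{11}$.

Let $e$ be the sum of the seminorms $\|\cdot\|_\omega$ of the off-diagonal parts of $\Sigma$ and $\Xi$. Cauchy--Schwarz, \eqref{eq:chiral} and Lemma \ref{lem:linear}(2) bound these traces by $Ca\sqrt\kappa\,e$. Therefore
\[
cw\,v_1+T^{-C}\eta\le Ca\sqrt\kappa\,e .
\]
If $a\le\eta^{2/3}$, the bound $e\le Ca$ makes this impossible for small $\eta$. If $a>\eta^{2/3}$, then $v_1\ge ca$ by \eqref{eq:av}. Moreover $e\le CLa^2\sqrt\kappa+CT^{-20}a+o(1)$ by \eqref{eq:close} and Lemma \ref{lem:linear}(4). We get
\[
cw\le CL\kappa a_*^2+CT^{-19}+o(1)=Cc_1w+CT^{-19}+o(1).
\]
This is false if $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:continuum}]
By Lemma \ref{lem:sides} the closed set $\{a=a_*\}$ separates the left side of $\B$ from the right side. So it contains a compact connected set $\mathcal K$ joining the top to the bottom. Let $s\in\mathcal K$. By \eqref{eq:av}, $v_1\asymp v_2\asymp a$ for small $\eta$.

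The entry of $(\mathbf H-\ii\eta)^{-1}$ between the root of the $i$th branch and the identity is $-G^i\mathsf a_i^*G^0$. Hence
\[
\partial_\sigma u_\eta=\tfrac12\tau\big(\partial_\sigma\mathbf H\,(\mathbf H-\ii\eta)^{-1}\big)=-\tfrac12\sum_i\tr\big((\partial_\sigma\mathsf a_i)G^i\mathsf a_i^*G^0\big).
\]
Insert \eqref{eq:defSigma}. The terms containing a bare $J$ vanish by \eqref{eq:NB}, so
\begin{equation}\label{eq:grad}
\partial_\sigma u_\eta=-\tfrac12\sum_i\tr\big(\dot\n_i\,\Xi^i\,\n_i^*\,\Xi^0\big),\qquad
\n_i\eqdf\begin{pmatrix}0&E^{1/2}A_{\bar i}^*F^{1/2}\\F^{1/2}A_iE^{1/2}&0\end{pmatrix}.
\end{equation}
Here $\dot\n_i$ is defined like $\n_i$, with $\dot A$ in place of $A$.

Replacing $E,F$ by $E_0,F_0$ shows that $\|\n_i\|_2+\|\dot\n_i\|_2\le C$. It also shows that, up to $O(T^{-20})$ in trace norm,
\[
\n_i^*\n_i=b_i^*\Omega b_i,\qquad \n_i\n_i^*=b_{\bar i}^*\Omega b_{\bar i}\le2\Omega .
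\]
For an operator $W$ of the form \eqref{eq:chiral} we have $\tr(\Omega WW^*)=\tr(\Omega W^*W)$. So by \eqref{eq:close} we may replace $\Xi$ by $\Theta^k\Sigma$ in both places in \eqref{eq:grad}. The error is $O(a^2(La\sqrt\kappa+T^{-1}))+o(1)$.

Since $\dot\n_ib_{\bar i}=0$, we may then replace $(\Theta^k\Sigma)^i$ by $(\Theta^k\Sigma)^0$. By Lemma \ref{lem:linear}(3) and (4),
\[
(\Theta^k\Sigma)^0=\ii c_{k-1}\diag\big(\omega_1(V)\Pi_1,\ \omega_2(U)\Pi_2\big)+O\big((wL+T^{-1})a\big).
\]
We obtain
\[
\partial_\sigma u_\eta=c_{k-1}^2\,\omega_1(V)\,\omega_2(U)\,\Re\sum_i\tr\big(F_0\dot A_iE_0A_i^*\big)+O(\sqrt{c_0}\,a^2)+o(1).
\]

At $\sigma=\frac\delta2$ the function $\ev_xE_0\ev_x^*$ on $\Lambda$ is positive and, by \eqref{eq:eigen}, fixed by $\mathsf R_\delta$. So it equals $c_2\varphi$ for some $c_2>0$ independent of $t$. For $s\in\B$ it follows that
\[
\sum_i\tr\big(F_0\dot A_iE_0A_i^*\big)=-c_2\int\log\mathcal T'\cdot\varphi\,d\nu+O(w).
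\]
The integral is positive, because $\varphi\nu$ is $\mathcal T$-invariant and $\mathcal T$ is eventually expanding. Taking $c_0$ small completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:density}}

\begin{prop}\label{prop:local}
For large $T$, $t_0\le|t|\le T$ and $T^{-1}\le r\le c_0$,
\[
\mu_X\big(D(\tfrac\delta2+\ii t,r)\big)\ge\frac{c\,r^2}{\big(\|M_{\delta/2+\ii t}\|_4^4+T^{-2}\big)(\log T)^3}.
\]
\end{prop}

\begin{proof}
Take $w=r/L$. Let $s_0=\frac\delta2+\ii t$, $D=D(s_0,r)$ and $m=\mu_\eta(D)$. In the interior of $D$,
\begin{equation}\label{eq:cauchy}
2\partial_su_\eta(s)=\int_D\frac{d\mu_\eta(z)}{s-z}+f(s)
\end{equation}
with $f$ holomorphic. The real part of the left side is $\partial_\sigma u_\eta$.

We first bound $f$. By \eqref{eq:GLZ}, $u_\eta\le T^C$ on $D(s_0,5)$, and $u_\eta(s_0+1)=o(1)$. So $m$ and the $L^1$ norm of $u_\eta$ on $D$ are at most $T^C$. Therefore $|f|\le T^C$ on $D(s_0,r/2)$. On the chord $\{\sigma=\frac\delta2+2w\}$ of this disc, \eqref{eq:right} gives $|f|\le m/w+o(1)$.

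Consider the part of $D(s_0,r/2)$ to the left of the chord. Seen from any point of $\B$, its circular boundary arc has harmonic measure at most $Cw/r=C/L$. The two constants theorem gives
\[
|f|\le C(m/w+T^{-3})\quad\text{on }\B .
\]
Since $a_*^2\ge cT^{-1}L^{-2}$, Proposition \ref{prop:continuum} and \eqref{eq:cauchy} show that
\[
\Re\int_D\frac{d\mu_\eta(z)}{s-z}\le-ca_*^2+Cm/w\qquad(s\in\mathcal K).
\]

The analytic capacity of a continuum is at least a quarter of its diameter. Tolsa \cite[Thm.~1.1]{To} proved that a compact set of analytic capacity $\gamma$ carries a positive measure of mass at least $c\gamma$ whose Cauchy transform is bounded by one almost everywhere. So $\mathcal K$ carries such a measure of mass $cw$. Integrate the last inequality against it. Since $\mu_\eta$ has a bounded density on $D$, Fubini's theorem shows that the left side becomes at least $-m$. Hence
\[
m\ge cwa_*^2=\frac{cr^2}{\kappa L^3}.
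\]
Now let $\eta\to0$ and use the second part of Lemma \ref{lem:S4}.
\end{proof}

Part 2 of Theorem \ref{thm:density} was proved in \S\S\ref{ss:measure}. By \eqref{eq:right} the support of $\mu_X$ lies in $\{\Re s\le\frac\delta2\}$. For $t\ne0$ and small $r>0$, Proposition \ref{prop:local} with $t_0=|t|$ and $T$ large shows that $\mu_X(D(\frac\delta2+\ii t,r))>0$. The support is closed, so part 1 follows.

By Lemma \ref{lem:S4} and Chebyshev's inequality, $\|M_{\delta/2+\ii t}\|_4^4\le CT^{-\delta}\log T$ on a subset of $[1,T]$ of measure at least $T/2$. Proposition \ref{prop:local} with $t_0=1$ gives part 3 for $r\le c_0$. The range $c_0\le r\le1$ follows after changing $c$. \qed

\section{Random covers and thin handles}

In this section $H=H_\infty$ and $N_n(s)=1-\LL_{s,\rho_n}$. For an operator $W$ on $H\otimes\C^n$ with $W-1$ of trace class, put
\[
\mathcal U_\eta(W)\eqdf\frac1{2n}\tr\log\frac{W^*W+\eta^2}{1+\eta^2},\qquad u_{n,\eta}(s)\eqdf\mathcal U_\eta(N_n(s)).
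\]
Thus $\mathcal U_0(W)=\frac1n\log|\det W|$.

\subsection{Singular values of random covers}

\begin{lem}\label{lem:hermitian}
Let $D$ be a disc and $\eta_n=n^{-1/10}$.
\begin{enumerate}
\item For fixed $\eta>0$, $u_{n,\eta}\to u_\eta$ uniformly on $D$, in probability.
\item For $\eta=\eta_n$ and for $\eta=\eta_n^2$ we have $\mathbb E\int_D|u_{n,\eta}-u|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\ne1$, $\frac1n\tr\rho_n(g)\to0$ in probability \cite{Ni}. Write $\log\frac{x+\eta^2}{1+\eta^2}$ as $x-1$ times a continuous function, and approximate that function by polynomials. This gives part 1.

For part 2 we use the master inequality \cite[Thm.~6.1]{CGTH}. It concerns a self-adjoint polynomial $\mathsf P$ of degree one in the $\gamma_i$ with matrix coefficients, of norm at most $\mathsf K$ in every unitary representation. For a real polynomial $f$ of degree $q$, it states that the expected normalized trace of $f(\mathsf P)$ in $\rho_n$, restricted to the complement of the constants, differs from its value in $\lambda$ by at most $C_dq^4n^{-1}\sup_{[-\mathsf K,\mathsf K]}|f|$.

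Compress each $A_i$ to the first $C\log n$ monomials on each disc. This changes it by $O(n^{-10})$ in trace norm. Let $\mathsf P$ be the Hermitization of the compressed $N$. For $n^{-1/5}\le\eta\le1$, Bernstein's theorem approximates $\log\frac{x^2+\eta^2}{1+\eta^2}$ within $n^{-10}$ on $[-\mathsf K,\mathsf K]$ by a polynomial of degree $C\eta^{-1}\log n$. The constants contribute $O(n^{-1}\log^2n)$. So $\mathbb Eu_{n,\eta}=u_\eta+o(1)$, uniformly on $D$ and in this range of $\eta$.

For the two values of $\eta$ in part 2 this gives $\mathbb E\int_D(u_{n,\eta}-u)\to0$. For fixed $\eta_0$ we also have $u_{n,\eta}\le u_{n,\eta_0}+O(\eta_0^2)$. By part 1, $\mathbb E\int_D(u_{n,\eta}-u)^+\to0$. Part 2 follows.
\end{proof}

\begin{lem}\label{lem:tail}
If $\|W-1\|_1\le Cn$ and $\|W^{-1}\|\le n^\alpha$, then with $\eta=\eta_n$ and as $n\to\infty$,
\[
\mathcal U_0(W)\ge\mathcal U_{\eta^2}(W)-C_\alpha\big(\mathcal U_\eta(W)-\mathcal U_{\eta^2}(W)\big)-o(1).
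\]
\end{lem}

\begin{proof}
Singular values $y\ge\frac12$ contribute $O(\eta^2)$ in total to the differences of these quantities. There are $O(n)$ others, so for them the normalizing denominators can be ignored. For $n^{-\alpha}\le y\le\frac12$,
\[
\log\Big(1+\frac{\eta^4}{y^2}\Big)\le C_\alpha\log\frac{y^2+\eta^2}{y^2+\eta^4}.
\]
Indeed, if $y\le\eta^2$ the left side is $O_\alpha(\log n)$ and the logarithm on the right is at least $c\log n$. If $y\ge\eta^2$, put $x=\eta^2/y^2\le\eta^{-2}$. The left side is at most $\eta^2x\le C\log(1+x/4)$, and $\log(1+x/4)$ is at most the logarithm on the right.
\end{proof}

\subsection{Attaching handles}\label{ss:handles}

The surface $X_n$ is glued from $n$ copies, called sheets, of $\mathbb H\setminus\D$. Fix a compact interval $\mathcal J\subset\R$ to the right of $I$. A \emph{handle} of size $\epsilon$ has two \emph{feet} $(x,p)$ and $(y,q)$, where $x,y$ are sheets and $p,q\in\mathcal J$. Remove the half disc of radius $\epsilon$ about $p$ from sheet $x$, and the one about $q$ from sheet $y$. Glue their boundaries by $g(z)=q-\epsilon^2/(z-p)$.

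We always use at most $n$ handles, of size at most $n^{-\alpha}$ with $\alpha$ large, and we keep all the points $p,q$ at mutual distance at least $n^{-2}$. If $X_n$ is connected, the resulting surface $Y$ is a Schottky surface.

Its zeta function is $\det(1-\LL_Y)$, by the same trace computation as for $X$ \cite[Ch.~15]{Bor}. Here $\LL_Y$ is defined like $\LL_{s,\rho_n}$, with one extra disc for each foot. We give this disc radius $n^{-2}/4$ and use its Bergman space with normalized area. The handle above takes a function $f$ on the disc about $q$ to $g'(z)^sf(gz)$, on every disc of sheet $x$ except the one about $p$. It acts in the same way through $g^{-1}$, with the feet exchanged.

Let $s$ range over a compact subset of $\{\sigma>0\}$. The blocks of $\LL_Y$ that start in an extra disc have trace norm at most $n^{C-2\alpha\sigma}$, and the others have norm at most $n^C$. If $\alpha$ is large, the Schur complement formula gives
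\begin{equation}\label{eq:schur}
Z_Y(s)=(1+o(1))\det\big(N_n(s)-\EE(s)\big),\qquad\|\EE(s)\|_1\le n^{-3}.
\end{equation}
We write $\mathcal G(s)=(N_n(s)-\EE(s))^{-1}$.

\begin{prop}\label{prop:handles}
Let $\mathcal S$ be a compact subset of $\{\sigma>0\}\setminus\R$, and let $l,C_0,\alpha$ be given. There is $\alpha'$ such that the following holds for large $n$. If $s_1,\dots,s_l\in\mathcal S$ satisfy $|Z_{X_n}(s_j)|\ge e^{-C_0n}$, then one can attach $O(n/\log n)$ handles of size at most $n^{-\alpha}$ so that $\|\mathcal G(s_j)\|\le n^{\alpha'}$ for all $j$.
\end{prop}

\begin{proof}
We may enlarge $\alpha$. We attach the handles one at a time. Let $Y$ be the current surface, and let $s\in\mathcal S$ with $Z_Y(s)\ne0$.

\emph{Step 1: the effect of one handle.} For a possible new foot $(x,p)$, let $\xi_{x,p}$ be the function equal to $((z-p)^2)^{-s}$ on every disc of sheet $x$ and zero elsewhere. Let $\psi_{y,q}(f)$ be the value at the point $q$ of sheet $y$ of the sum defining $\LL_Yf$, with no term omitted. Put
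\[
S(y,q;x,p)\eqdf\psi_{y,q}(1-\LL_Y)^{-1}\xi_{x,p}+\mathbf 1\{x=y,\ p\ne q\}\,|p-q|^{-2s}.
\]
For large $\sigma$ this is a sum, over reduced paths, of terms $(\gamma'(q)/(\gamma q-p)^2)^s$. Each term is unchanged when the path is reversed and the feet are exchanged. So $S$ is symmetric in the two feet, and by analytic continuation this holds for all $s$.

Let $Y'$ be obtained by adding a handle of size $\epsilon$ with these feet. We have $g'(z)^s=\epsilon^{2s}((z-p)^2)^{-s}$ and $g(z)=q+O(\epsilon^2n^2)$ on the relevant discs. Thus the Schur complement on the two new discs is the identity minus an operator of rank two, up to an error $\epsilon^{2\sigma+2}n^C(1+\|\mathcal G\|)$ in trace norm. If $\epsilon^{2\sigma}\|\mathcal G\|\le n^3$, this gives
\begin{equation}\label{eq:ratio}
\frac{Z_{Y'}(s)}{Z_Y(s)}=\big(1-\epsilon^{2s}S(y,q;x,p)\big)^2-\epsilon^{4s}S(x,p;x,p)S(y,q;y,q)+O(\epsilon^2n^C),
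\end{equation}
with $C$ independent of $\alpha$.

\emph{Step 2: the kernel $S$ detects $\mathcal G$.} For $p,q\in\mathcal J$ let $\xi_p\in H$ be the function $((z-p)^2)^{-s}$, and let $\psi_q(f)=\sum_i\gamma_i'(q)^sf(\gamma_iq)$. We claim that the $\psi_q$ span a dense subspace of $H^*$, and the $\xi_p$ a dense subspace of $H$.

Suppose $\psi_q(f)=0$ for all $q\in\mathcal J$. Continue this identity analytically in $q$ along a loop that encircles only $D_{\bar i}$. The $i$th term is multiplied by $e^{\pm4\pi\ii s}\ne1$ and the others are unchanged. So each term vanishes, and $f=0$. Similarly, if a functional kills all $\xi_p$, then so does its component on each disc. Expanding at $p=\infty$ shows that this component kills all polynomials, so it is zero. This proves the claim.

The operator $\mathcal A=\sum_iA_i$ is compact. By the claim it is a norm limit of finite rank operators whose functionals are among the $\psi_q$, and also of ones whose range is spanned by vectors $\xi_p$. So for each $\kappa'>0$ there are a finite set $\mathcal P\subset\mathcal J$ and a constant $C$ such that
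\begin{equation}\label{eq:ehrling}
\|\mathcal AW\mathcal A\|\le\kappa'\|W\|+C\max_{p,q\in\mathcal P}|\psi_qW\xi_p|
\end{equation}
for all operators $W$ on $H$. By compactness this is uniform in $s\in\mathcal S$. It persists, with $2\kappa'$, if the points are moved by $O(1/n)$. So we may assume that $p$ and $q$ are admissible positions for a new handle.

Write $\LL_{s,\rho_n}=(\mathcal A\otimes1)\mathsf U$, with the unitary $\mathsf U=\sum_i\mathbf 1_{D_i}\otimes\rho_n(\gamma_i^{-1})$. Let $g_*$ be the largest norm of a block $(\mathsf U\mathcal G)_{yx}$ between two sheets, so that $\|\mathcal G\|\le ng_*$. With $\LL'=\LL_{s,\rho_n}+\EE$ we have $\mathcal G=1+\LL'+\LL'\mathcal G\LL'$. Apply \eqref{eq:ehrling} to the blocks of $\mathsf U\mathcal G$, with $\kappa'$ small. Using $\|\EE\|\le n^{-3}$ we get
\[
g_*\le C+\tfrac12g_*+C\max|\psi_q(\mathsf U\mathcal G)_{yx}\xi_p| .
\]
For large $\alpha$, $S(y,q;x,p)$ differs from $\psi_q(\mathsf U\mathcal G)_{yx}\xi_p$ by $O(n^C+n^{-3}\|\mathcal G\|)$. Hence there is an admissible pair of feet with
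\begin{equation}\label{eq:detect}
|S(y,q;x,p)|\ge c\|\mathcal G\|/n-n^C .
\end{equation}

\emph{Step 3: iteration.} Suppose $\max_j\|\mathcal G(s_j)\|>n^{\alpha'}$. Define $\epsilon_0$ by
\[
\max_j\ \epsilon_0^{2\Re s_j}\|\mathcal G(s_j)\|=n^3,
\]
and let $j_*$ attain this maximum. If $\alpha'$ is large then $\epsilon_0\le n^{-\alpha}$. Choose the feet by \eqref{eq:detect} at $s_{j_*}$. Then $|\epsilon_0^{2s}S(y,q;x,p)|\ge cn^2$ at $s=s_{j_*}$.

For $\epsilon=\epsilon_0e^{-z}$ with $z\in[0,1]$, the main term of \eqref{eq:ratio} at $s_j$ is a combination of $1$, $e^{-2s_jz}$ and $e^{-4s_jz}$, with constant coefficient one. By compactness, such a combination has modulus at least $c$ times its largest coefficient outside a set of $z$ of measure $1/(2l)$. So for some $z$ the ratio \eqref{eq:ratio} has modulus at least $c$ at every $s_j$, and at least $cn^2$ at $s_{j_*}$. This handle multiplies $\prod_j|Z_Y(s_j)|$ by at least $n$.

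The product starts above $e^{-lC_0n}$ and by \eqref{eq:schur} it stays below $e^{Cn}$. So the process stops after $O(n/\log n)$ steps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

Enumerate as $D_{(1)},D_{(2)},\dots$ the discs in $\{\sigma>0\}\setminus\R$ with rational center and radius. Let $\bar u_j$ be the mean of $u$ on $D_{(j)}$. Fix $l$.

The subharmonic functions $\frac1n\log|Z_{X_n}|$ are locally uniformly bounded above, and are bounded below at $s=2$. So they are bounded in $L^1_{\rm loc}$. The set where $u\ge\bar u_j$ has positive measure in $D_{(j)}$. By Lemma \ref{lem:hermitian}(2) there is therefore $C_0$ such that, with probability tending to one, there are points $s_j\in D_{(j)}$, $j\le l$, with
\[
|Z_{X_n}(s_j)|\ge e^{-C_0n},\qquad u(s_j)\ge\bar u_j,\qquad|u_{n,\eta_n}(s_j)-u(s_j)|+|u_{n,\eta_n^2}(s_j)-u(s_j)|=o(1).
\]
Attach handles by Proposition \ref{prop:handles} with $\alpha\ge l$, and call the result $Y_n$. For $\eta\ge\eta_n^2$, the perturbation $\EE$ changes $\mathcal U_\eta$ by $o(1)$. So \eqref{eq:schur} and Lemma \ref{lem:tail} show that $y_n\eqdf\frac1n\log|Z_{Y_n}|$ satisfies
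\begin{equation}\label{eq:lower}
\max_{D_{(j)}}y_n\ge\bar u_j-o(1)\qquad(j\le l).
\end{equation}

Now let $l=l(n)\to\infty$ slowly enough, and attach no handles when the construction fails. The number of handles is $o(n)$ and their sizes are at most $n^{-l(n)}$. So \eqref{eq:schur} holds locally uniformly on $\{\sigma>0\}$. For fixed $\eta$, Lemma \ref{lem:hermitian}(1) then gives $y_n\le u_\eta+O(\eta^2)+o(1)$ locally uniformly, in probability.

Every subsequence has a further subsequence along which these bounds and \eqref{eq:lower} hold almost surely, for all $j$ and all rational $\eta$. Let $y$ be a subharmonic limit point of $y_n$ in $L^1_{\rm loc}$ along it. Then $y\le u$. By Hartogs' lemma and \eqref{eq:lower}, $\max_{D_{(j)}}y\ge\bar u_j$ for every $j$. Shrink the discs to a Lebesgue point of $u$ and use the upper semicontinuity of $y$. This gives $y\ge u$ almost everywhere. Hence $y_n\to u$ in $L^1_{\rm loc}(\{\sigma>0\})$ in probability. Taking Laplacians gives the convergence of the resonances.

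Finally, $\delta(Y_n)\ge\delta$, because the group of $Y_n$ contains that of $X_n$. For $s\in[\delta+\epsilon,1]$ the Neumann series bounds $\|N_n(s)^{-1}\|$ independently of $n$. By \eqref{eq:schur}, $Z_{Y_n}$ has no zero in this interval for large $n$. Since $\delta(Y_n)$ is a zero of $Z_{Y_n}$, we get $\delta(Y_n)\to\delta$. \qed

\section{Proof of Theorem \ref{thm:main}}

Take $Y_n$ from Theorem \ref{thm:limit}. Resonances have real part less than one. So those being counted lie in the compact set $[\frac\delta4,1]\times[-T,T]$. By Theorem \ref{thm:density}(2) this set has $\mu_X$ measure at most $CT^{1+\delta}$, which gives the upper bound.

For the lower bound, choose at least $cT/r$ points $t\in[0,T-1]$ from the set in Theorem \ref{thm:density}(3), at mutual distance more than $r$. The discs $D(\frac\delta2+\ii t,\frac r2)$ are disjoint, and they lie in the open set
\[
\{\tfrac\delta2-r<\Re s<1,\ |\Im s|<T\}.
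\]
Each has measure at least $cr^2T^\delta(\log T)^{-4}$. So this open set has measure at least $crT^{1+\delta}(\log T)^{-4}$, and the lower bound follows from Theorem \ref{thm:limit}. \qed

\end{document}
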